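\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sus}{\Sigma^\infty_+}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\into}{\hookrightarrow}

\title{Stable splitting of configuration spaces of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for a fixed number of points, finitely many graphs account for the stable homotopy types of all graph configuration spaces. The suspension spectrum of $Conf_n(\Gamma)$ is an $S_n$-equivariant retract of a wedge of configuration spaces of topological subgraphs of $\Gamma$, whose size is bounded in terms of $n$ alone.

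As applications, a single finite list of graphs generates every generalized homology theory of $n$-point configurations, ordered or unordered, with no hypothesis on the theory. The same list detects every generalized cohomology theory. For connective theories in a fixed degree, one list serves for unordered configurations of any number of points, up to edge stabilization.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a graph, that is, a finite CW complex of dimension at most one. Its \emph{size} is its number of cells. We write $Conf_n(\Gamma)\subseteq \Gamma^n$ for the space of $n$-tuples of distinct points and put
\[
UConf_n(\Gamma)=Conf_n(\Gamma)/S_n .
\]

Agarwal, Banks, Gadish and Miyata \cite[Theorem 1.3.1]{ABGM} state that $\Gamma\mapsto E_i(UConf_n(\Gamma))$ is finitely generated over the opposite graph minor category whenever $E$ is a connective multiplicative homology theory with Noetherian coefficients. The generating graphs there may depend on $E$. We prove that this finiteness already holds for the stable homotopy types, and hence for all $E$ at once. Call a subspace of $\Gamma$ \emph{$N$-small} if it is homeomorphic to a graph of size at most $N$.

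\begin{theorem}[\textbf{Stable splitting}]\label{thm:main}
For every $n$ there is an integer $N=N(n)$ such that every graph $\Gamma$ has $N$-small subspaces $H_1,\dots,H_r$ for which the map
\[
\bigvee_{a=1}^r \Sus Conf_n(H_a)\longrightarrow \Sus Conf_n(\Gamma)
\]
induced by the inclusions has a homotopy section in spectra with $S_n$-action. The corresponding map for $UConf_n$ therefore has a homotopy section as well.
\end{theorem}

Surjectivity on ordinary homology would not imply such a splitting, even with all coefficients, as the collapse $\mathbb{CP}^2\to S^4$ shows. We build the section from two constructions.
\begin{itemize}
\item \emph{Contraction} (\S\ref{sec:contraction}). In a long chain of increasing blocks, $n$ points can be shifted stably so as to vacate the first block. The length required depends only on $n$.
\item \emph{Deletion} (\S\ref{sec:deletion}). In a graph with a large clique minor or a suitable flat wall, the motion of the points inside a region can be closed up by a mirror image of that region, simulated elsewhere in the graph. Subtracting the closed motions empties the region.
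\end{itemize}

\begin{remark}[Origin of the methods]
The division into cliques, flat walls and bounded treewidth follows the irrelevant vertex method of Robertson and Seymour \cite{RS13}. The shift lifts to spectra the Nullstellensatz designs of Buss and Pitassi for the induction principle \cite{BP}. We use the labelled graph minor theorem, the flat wall theorem and a computation of Ko and Park, each stated where it is needed. We use no categorical Noetherianity.
\end{remark}

\subsection{Application 1: finite generation for all homology theories}

\begin{theorem}\label{thm:homology}
Fix $n$, and let $E$ be any spectrum and $i$ any integer.
\begin{enumerate}
\item For every graph $\Gamma$, the groups $E_i(Conf_n(\Gamma))$ and $E_i(UConf_n(\Gamma))$ are spanned by classes supported on $N(n)$-small subspaces.
\item As representations of the opposite graph minor category, both are generated by their values on a finite list of graphs that depends only on $n$. They are finitely generated if $E$ is multiplicative, $E_0$ is Noetherian and each $E_q$ is a finitely generated $E_0$-module.
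\end{enumerate}
\end{theorem}

Part (2) contains the statement of \cite{ABGM}, and it also covers periodic theories such as $KU$ and $KO$.

\begin{remark}[Earlier work]
The argument in \cite{ABGM} rests on the Noetherianity of the opposite graph minor category announced in \cite{MPR}. That property holds for graphs of bounded first Betti number \cite{MR}, but Ai and Shi \cite{AS} have disproved it in general. They prove it for representations that see only the injection on edges induced by a minor morphism. This excludes $H_1(Conf_1(\Gamma))=H_1(\Gamma)$, since the image of a loop depends on the edges contracted.

For $E=H\Z$, part (1) is the universal finite generation conjecture of Knudsen and Ramos \cite[Conjecture 1.2]{KR}, who proved it for cographs. Explicit generators are known for ordinary homology of $UConf_n$ in degree one \cite{KP}, and in degree two for planar graphs \cite{AK}. They are also known for $H_2(Conf_2)$ \cite{HNT}.
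\end{remark}

\subsection{Application 2: cohomology and K-theory}

A splitting is preserved by every additive functor, of either variance.

\begin{corollary}\label{cor:cohomology}
Fix $n$. The following hold for $UConf_n$, and likewise for $Conf_n$.
\begin{enumerate}
\item For any spectrum $E$, a class in $E^i(UConf_n(\Gamma))$ is zero if it restricts to zero on $UConf_n(H)$ for every $N(n)$-small $H\subseteq\Gamma$.
\item The representation $\Gamma\mapsto\operatorname{Hom}(K^0(UConf_n(\Gamma)),\Z)$ of the opposite graph minor category is finitely generated.
\item For each prime $p$, only finitely many indecomposable spectra occur as summands of the $p$-completions of $\Sus UConf_n(\Gamma)$, as $\Gamma$ ranges over all graphs.
\end{enumerate}
\end{corollary}

Part (2) is \cite[Conjecture 1.3.3]{ABGM}.

\subsection{Application 3: all numbers of points at once}

Adding a point to an edge defines the edge stabilization maps of An, Drummond-Cole and Knudsen \cite{ADK}. Allowing them removes the dependence on $n$ in each fixed degree.

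\begin{theorem}\label{thm:all-n}
For every $i\geq0$ there is an $N$ with the following property. For every connective spectrum $E$ and every graph $\Gamma$ without isolated vertices, $\bigoplus_n E_i(UConf_n(\Gamma))$ is generated under edge stabilization by classes of at most $2i$ points supported on $N$-small subspaces.
\end{theorem}

Our use of well-quasi-ordering means that we obtain no explicit value for these constants.

\begin{problem}
Give an explicit upper bound for $N(n)$.
\end{problem}

\section{Key Lemmas}

Fix $n\geq1$. Until \S\ref{sec:applications}, graphs have no loops but may have parallel edges. For a vertex set $X$, we write $\Gamma[X]$ for the induced subgraph, $\Gamma-X$ for the result of deleting $X$, and $N(X)$ for the set of neighbours of $X$ outside $X$.

Diagrams of spectra are functors to the $\infty$-category of spectra. Colimits are homotopy colimits, and equalities of stable maps are homotopies. An object $X$ is \emph{spanned} by a family of maps $X_a\to X$ if its identity is a finite sum of maps factoring through them. This notion is transitive and is preserved by exact functors.

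For a finite set $I$, let $D_I(\Gamma)\subseteq\Gamma^I$ be the union of all products of pairwise disjoint closed cells. By Abrams' theorem \cite{Ab}, the inclusion $D_n(\Gamma)\into Conf_n(\Gamma)$ is an equivalence once $\Gamma$ is sufficiently subdivided. For $n=2$ it is enough that $\Gamma$ be simple.

\subsection{Pieces and domination}

A \emph{piece} is a graph $U$ with a set $Z$ of vertices called \emph{ports}. Its \emph{interior} is the space $U^\circ=U\setminus Z$. A graph is a piece with no ports. A \emph{subpiece} of $U$ is a subgraph $U'$, with its own ports, such that $U'^\circ$ is an open subset of $U^\circ$. It is \emph{proper} if it is a proper subgraph.

For pieces with the same ports, we call $U'$ a \emph{minor} of $U$, and write $U'\leq U$, if it has a \emph{model} in $U$. This consists of disjoint trees $T_v\subseteq U$ for the vertices of $U'$, with $z\in T_z$ for each port, and distinct edges $\tilde e$ joining $T_u$ to $T_v$ for the edges $e=uv$. The vertex sets of the trees are the \emph{branch sets}. A \emph{minor map} is a continuous map $U'\to U$ that fixes the ports, sends $v$ into $T_v$, and sends $e$ into $T_u\cup\tilde e\cup T_v$. It sends disjoint closed cells into disjoint subgraphs, so it acts on each $D_I$. Minor maps compose, and two minor maps for the same model are homotopic through minor maps.

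Call a graph \emph{atomic} if $\Sus D_n(\Gamma)$, with its $S_n$-action, is not spanned by the proper minors of $\Gamma$. Our goal is to show that there are finitely many atomic graphs.

Let $\mathcal K_Z$ be the following category. Its objects are pairs $(I,T)$ with $|I|\leq n$ and $T\subseteq Z$. A morphism $(I,T)\to(I',T')$ requires $T\subseteq T'$ and consists of injections $I\into I'$ and $I'\setminus I\into T'\setminus T$. A piece defines a diagram on $\mathcal K_Z$,
\[
[U](I,T)=\Sus D_I\big(U-(Z\setminus T)\big),
\]
in which a morphism places the new points at the specified ports. This is a free cell diagram. Its generators are the cells with no coordinate equal to a port, each attached at $(I,T)$ with $T$ the set of ports met by its closed factors. The automorphisms of $I$ permute these generators freely. The empty configuration gives a \emph{unit} $[Z]\to[U]$, and $[Z]$ is the free diagram on $(\emptyset,\emptyset)$.

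A map $[U]\to[U']$ is \emph{pointed} if it has degree one at $(\emptyset,\emptyset)$, or equivalently if it preserves units. If a pointed map exists we say that $U'$ \emph{dominates} $U$ and write $U\preceq U'$. This relation is transitive, and $U\leq U'$ implies $U\preceq U'$.

Suppose $(U,Z)$ is a subpiece of $(U_1,Z_1)$, and let $Y=U_1\setminus U^\circ$. Put
\begin{equation}\label{eq:weight}
\Omega\big((I,T),(J,T_1)\big)=\coprod_{I\into J}D_{J\setminus I}\big(Y-T-(Z_1\setminus T_1)\big)
\end{equation}
if $T\cap Z_1\subseteq T_1$, and let it be empty otherwise. Placing points at ports makes $\Omega$ a functor on $\mathcal K_Z^{op}\times\mathcal K_{Z_1}$. The coend with $\Omega$ is an exact \emph{gluing functor}. Comparing free cells shows that it sends $[U']$ to $[Y\cup_Z U']$ for every piece $U'$ with ports $Z$. Thus domination is preserved by gluing.

For several subpieces that meet only in common ports, the same formula, with the sets $T$ required to be disjoint, gives a functor that is exact in each variable.

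\begin{lemma}\label{lem:many}
Suppose $\Gamma$ has $n+1$ subpieces that meet only in common ports, each dominated by a proper minor of itself. Then $\Gamma$ is not atomic.
\end{lemma}
\begin{proof}
Each of these pieces $(U_a,Z_a)$ has a pointed endomorphism $\pi_a$ of $[U_a]$ that factors through a proper minor map. The map $1-\pi_a$ kills the unit, so it factors through $[U_a]/[Z_a]$. Every generating cell of this quotient carries at least one point. Gluing $n+1$ such quotients therefore gives zero on configurations of $n$ points. Hence $\bigotimes_a(1-\pi_a)$ is null on $\Sus D_n(\Gamma)$. Expanding the product writes the identity as a sum of maps through proper minors.
\end{proof}

\subsection{Linear choices}

Suppose each cell $\sigma$ in a diagram $D$ of regular cell complexes is given a finite set $\operatorname{supp}\sigma$. Suppose that supports shrink on passing to faces, and that the structure maps are inclusions of subcomplexes respecting supports. For a presheaf of spectra $\Phi$ on the possible supports, put
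\[
D\langle\Phi\rangle=\operatorname{colim}_\sigma\Phi(\operatorname{supp}\sigma),
\]
with the colimit taken objectwise over the opposite of the face poset. This is exact in $\Phi$. If $\Lambda$ is a presheaf of sets, then $D\langle\Sus\Lambda\rangle$ is the suspension spectrum of the complex with one copy of $\sigma$ for each element of $\Lambda(\operatorname{supp}\sigma)$. Indeed, the face poset of that complex is the category of elements.

For $J\subseteq\{1,\dots,m\}$, extend each function $z\colon J\to\{0,1\}$ by $z_0=1$ and $z_{m+1}=0$. Let $\Lambda_m(J)$ be the set of those $z$ for which $(z_i,z_{i+1})\neq(1,0)$ whenever both values are defined. Let $\Sph_{\leq d}$ be the presheaf equal to the sphere spectrum on sets of size at most $d$ and to zero on larger sets. No such $z$ is defined on all of $\{1,\dots,m\}$, but stably there is a consistent choice on small sets.

\begin{lemma}\label{lem:design}
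For $m=2^d$ there is a map $\phi\colon\Sph_{\leq d}\to\Sus\Lambda_m$ of degree one at $\emptyset$.
\end{lemma}
\begin{proof}
We suppress $\Sus$. The presheaf $\Sph_{\leq0}$ is represented by $\emptyset$, which settles $d=0$. Suppose $\phi$ is given for $d$. Define $L\supseteq\Lambda_m$ by leaving $z_{m+1}$ undefined, and $R\supseteq\Lambda_m$ by leaving $z_0$ undefined. View subsets of $\{1,\dots,2m\}$ as pairs $(J_1,J_2)$. Then $\Lambda_{2m}=(\Lambda_m\times R)\cup(L\times\Lambda_m)$, so $\Lambda_{2m}$ is the fiber of
\[
q\wedge q\colon L\wedge R\longrightarrow (L/\Lambda_m)\wedge(R/\Lambda_m).
\]

The constant functions give maps $\mathbf 1\colon\Sph\to L$ and $\mathbf 0\colon\Sph\to R$ from the constant presheaf. The differences $\mathbf 1-\phi$ and $\mathbf 0-\phi$ have degree zero at $\emptyset$. They therefore factor through maps $\alpha$ and $\beta$ defined on $\bar\Sph=\Sph_{\leq d}/\Sph_{\leq0}$. If $J_1,J_2$ are nonempty and $|J_1|+|J_2|\leq d+1$, then both have size at most $d$. So there is a map $\kappa\colon\Sph_{\leq d+1}\to\bar\Sph\wedge\bar\Sph$ that is the identity on these pairs and zero on the others. Put
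\[
\phi'=\mathbf 1\wedge\mathbf 0-(\alpha\wedge\beta)\kappa\colon\ \Sph_{\leq d+1}\longrightarrow L\wedge R .
\]
Since $L/\Lambda_m$ vanishes at $\emptyset$, maps to it from $\bar\Sph$ are the same as maps from $\Sph_{\leq d}$. As $q\phi=0$, the map $q\alpha$ is the one induced by $q\mathbf 1$. Likewise $q\beta$ is induced by $q\mathbf 0$. Hence $(q\wedge q)\phi'=0$, and $\phi'$ lifts to $\Lambda_{2m}$. Its degree at $\emptyset$ is one.
\end{proof}

\subsection{Closing up and clearing}

We will need to track which of a few \emph{marked} vertices are in use. Given a set $M$ of marks, let $\bD_j(H)$ be the $S_j$-equivariant cube
\[
T\longmapsto\Sus D_j\big(H-(M\setminus T)\big),\qquad T\subseteq M .
\]
Marks that do not lie in $H$ have no effect. Unmarking a vertex is restriction to a face of the cube, so it is exact. For equivariant cubes $X$ and $Y$ put
\[
(X\boxtimes Y)(T)=\operatorname{Ind}_{S_j\times S_{n-j}}^{S_n}\operatorname{colim}_{T_1\sqcup T_2\subseteq T}X(T_1)\wedge Y(T_2).
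\]
This is exact in each variable. For the cell complexes considered here, its cells are the products of two cells that use no common mark.

For a piece $U$, let $\bB_j(U)$ be the quotient of $\bD_j(U)$ by the configurations with a point at a port. A subgraph $H\subseteq U$, with the inherited ports, gives an inclusion $\bB_j(H)\to\bB_j(U)$. A subpiece $U'$ gives a \emph{collapse} $\bB_j(U)\to\bB_j(U')$. For a graph, $\bB_j(\Gamma)=\bD_j(\Gamma)$.

\begin{lemma}\label{lem:mirror}
Let $U\preceq G$ be pieces with ports $Z$, let all marks lie in $U$, and let $j\leq n$. Then the collapse $\bD_j(U\cup_Z G)\to\bB_j(U)$ has a section.
\end{lemma}
\begin{proof}
First let $G=\bar U$ be a second copy of $U$. Take the support of a cell of $D=D_j(U)$ to be the set of its coordinates that are not ports, and let $\Lambda(I)=\{0,1\}^I$. Then $D\langle\Sus\Lambda\rangle$ is the preimage of $D$ under the fold map, which is a subcomplex of $\bD_j(U\cup_Z\bar U)$. Also $\bB_j(U)=D\langle\delta\rangle$, where $\delta$ is $\Sph$ on the full set of coordinates and zero elsewhere.

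The presheaves $\Sus\Lambda$ and $\delta$ are the $j$th external smash powers of the arrows $\Sph\vee\Sph\to\Sph$ and $\Sph\to0$. The collapse is the power of the projection to the first summand. The power of $(1,-1)\colon\Sph\to\Sph\vee\Sph$, the fiber of the fold map, is an equivariant section.

For general $G$, the collapse is induced by a quotient of \eqref{eq:weight}, with $Y=U$. This quotient kills the terms with $I\neq\emptyset$ and the configurations with a point in $Z$. So the collapse is natural for maps of diagrams in the variable $[G]$. The unit induces an equivalence on its target, and hence a pointed map $[\bar U]\to[G]$ induces the identity of $\bB_j(U)$. Such a map carries the section just constructed to the required one.
\end{proof}

\begin{lemma}\label{lem:clear}
Let $\Gamma$ be a graph with marks $M$, and $\mathcal H$ a family of subgraphs. Let $U_0,U_1',U_1,\dots,U_n',U_n$ be subpieces with increasing interiors. For $1\leq j\leq n$, let $M_j\supseteq M$ contain every port of $U_j'$ outside $U_j^\circ$. Suppose that, with marks $M_j$, the cube $\bD_{n-j}(\Gamma\setminus U_j^\circ)$ is spanned by subgraphs $H$ for which there is a subgraph $K\subseteq\Gamma$ such that
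\begin{enumerate}
\item $K\cup H\in\mathcal H$, and all common vertices of $K$ and $H$ lie in $M_j$;
\item the collapse $\bB_j(U_j)\to\bB_j(U_j')$ factors through $\bD_j(K)\to\bD_j(\Gamma)\to\bB_j(U_j')$.
\end{enumerate}
Then $\bD_n(\Gamma)$ is spanned by the members of $\mathcal H$ and $\Gamma\setminus U_0^\circ$.
\end{lemma}
\begin{proof}
Let $X_j(U)\subseteq\bD_n(\Gamma)$ be the subcomplex of configurations with at most $j$ points in $U^\circ$. With marks $M_j$, the map $X_j(U_j)\to X_j(U_j')/X_{j-1}(U_j')$ is the composite
\begin{align*}
X_j(U_j)&\to\bB_j(U_j)\boxtimes\bD_{n-j}(\Gamma\setminus U_j^\circ)\\
&\to\bB_j(U_j')\boxtimes\bD_{n-j}(\Gamma\setminus U_j^\circ)\to X_j(U_j')/X_{j-1}(U_j').
\end{align*}
The last arrow exists because cells of its two factors can meet only at marks. By hypothesis, the composite is a sum of maps that factor through the juxtapositions $\bD_j(K)\boxtimes\bD_{n-j}(H)\to X_j(U_j')$. Subtract this sum from the inclusion $X_j(U_j)\to X_j(U_j')$. The difference lifts to $X_{j-1}(U_j')$, which lies in $X_{j-1}(U_{j-1})$.

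Thus the inclusion of $X_j(U_j)$ in $\bD_n(\Gamma)$ is a sum of maps through members of $\mathcal H$ and a map through $X_{j-1}(U_{j-1})$. This remains true with marks $M$. Iterate from $X_n(U_n)=\bD_n(\Gamma)$ down to $X_0(U_0)=\bD_n(\Gamma\setminus U_0^\circ)$.
\end{proof}

\section{Contraction}\label{sec:contraction}

Fix a finite set $A$ and an integer $k\geq0$. A \emph{block} is a piece whose ports are $A$, $k$ left ports and $k$ right ports, all distinct. It must contain $k$ disjoint paths avoiding $A$, its \emph{rails}, that join corresponding left and right ports. Blocks are concatenated by gluing right ports to left ports and identifying the copies of $A$. Omitting a block from a concatenation gives a minor, by contracting its rails.

\begin{proposition}\label{prop:shift}
Let $m=4^n$. If $C_1\leq C_2\leq\dots\leq C_{m+1}$ are blocks, then
\[
C_1C_2\cdots C_{m+1}\ \preceq\ C_2\cdots C_{m+1}.
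\]
\end{proposition}
\begin{proof}
Call the two sides $P$ and $P'$, and regard $P'$ as a subgraph of $P$. Choose minor maps $\mu_i\colon C_i\to C_{i+1}$. Give level $0$ to the left ports of $P$, and level $i$ to the vertices of $C_i$ other than $A$ and its left ports. Give each edge of $C_i$ the two levels $i-1$ and $i$. The support of a cell of $D_I(P)$ is the set of levels in $\{1,\dots,m\}$ of its coordinates. It has at most $2n$ elements and does not change when points are added at ports.

Let $z\in\Lambda_m(J)$. On the subgraph of cells whose levels all lie in $J\cup\{0,m+1\}$, define a map $f_z$ as follows. It fixes $A$ and sends the left ports of $P$ to those of $P'$. It fixes a vertex of level $i\geq1$ if $z_i=0$, and applies $\mu_i$ to it if $z_i=1$. On an edge of $C_i$ it is
\begin{itemize}
\item the identity, if $(z_{i-1},z_i)=(0,0)$;
\item $\mu_i$, if $(z_{i-1},z_i)=(1,1)$;
\item $\mu_i$, prolonged back along a rail of $C_i$ at each end that is a left port of $C_i$, if $(z_{i-1},z_i)=(0,1)$.
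\end{itemize}
This map is continuous and compatible with restricting $z$. Since $z_0=1$ and $z_{m+1}=0$, it lands in $P'$ and respects ports.

On a maximal interval $[a,b]$ of $J\cup\{0,m+1\}$, the function $z$ is nondecreasing. There $f_z$ is a minor map: it fixes some blocks, runs along the rails of at most one block, and shifts the rest. Outside $A$, the vertices of its model have levels in $[a,b+1]$, while the next interval begins at $b+2$ or later. So $f_z$ is a minor map on its whole domain.

The maps $f_z$ therefore assemble to a map $D\langle\Sus\Lambda_m\rangle\to[P']$, where $D$ is the diagram of spaces underlying $[P]$. Lemma \ref{lem:design} gives a map $[P]=D\langle\Sph_{\leq2n}\rangle\to D\langle\Sus\Lambda_m\rangle$, and the composite is pointed.
\end{proof}

We combine this with the rooted graph minor theorem, a case of \cite[1.7]{RS23}: pieces with a fixed set of ports are well-quasi-ordered by $\leq$. Say that a piece \emph{occurs} if it is a subpiece of some atomic graph.

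\begin{corollary}\label{cor:konig}
Let $\mathcal R$ be an infinite set of isomorphism classes of pieces that occur, each with at most $k$ ports. Then there are an integer $q$ and infinitely many $U\in\mathcal R$ such that every proper subpiece of $U$ belonging to $\mathcal R$ has size at most $q$.
\end{corollary}
\begin{proof}
Define the height of a member of $\mathcal R$ as the length of a longest chain of proper subpieces in $\mathcal R$ below it. If some height is attained infinitely often, the least such height gives the claim. Otherwise K\H{o}nig's lemma gives an infinite strictly increasing chain $(U_i,Z_i)$ of pieces that occur. We show that this is impossible.

Choose such a chain, not necessarily in $\mathcal R$, with the bound $k$ on its ports least possible. Let $C_i=U_{i+1}\setminus U_i^\circ$. If $C_i$ does not contain $k$ disjoint paths from $Z_i$ to $Z_{i+1}$, Menger's theorem gives a piece between $U_i$ and $U_{i+1}$ with fewer than $k$ ports. By minimality this happens only finitely often, so we may assume that it never does. The paths then concatenate to $k$ disjoint paths, each of which is infinite or eventually stationary. After passing to a subsequence, any two of the $Z_i$ meet in the same set $A$, and the $C_i$ are blocks.

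By well-quasi-ordering, all but finitely many $C_i$ are minors of infinitely many later ones. So every sufficiently late run of consecutive blocks is a minor of a long enough run immediately following it. After regrouping we have $C_1\leq C_2\leq\cdots$. Proposition \ref{prop:shift} now gives $n+1$ consecutive runs, each dominated by a proper minor of itself. They all lie in one $U_i$, which contradicts Lemma \ref{lem:many}.
\end{proof}

The second consequence of the shift is that mirror images can be taken to have bounded size. A \emph{bead} is a piece whose ports are $A$ and one or two further vertices, its \emph{ends}. Let $\Theta$ be a finite set of beads. A \emph{$\Theta$-drawing} is obtained from an underlying graph, with an ordered list of distinct \emph{terminals}, in three steps: add $A$, attach one-ended beads from $\Theta$ at vertices, and replace some edges by two-ended beads from $\Theta$. Its ports are $A$ and the terminals. It is \emph{planar} if the underlying graph embeds in a disc with the terminals on the boundary in order. For $A=\Theta=\emptyset$, every piece is a drawing.

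\begin{corollary}\label{cor:drawing}
Every $\Theta$-drawing with $k$ terminals is dominated by one whose size is bounded in terms of $n$, $k$, $A$ and $\Theta$. The latter may be taken planar if the former is.
\end{corollary}
\begin{proof}
Decorate every unit square of a rectangular grid in the same way. Attach each one-ended bead at its top right corner, and put each two-ended bead, in both directions, parallel to its top edge. In the non-planar case also add both diagonals.

The given drawing is a minor of a large enough such grid, with the terminals on the left side. To see this, draw the underlying graph in general position and approximate it on a fine grid, using the diagonals for crossings.

The columns of squares are identical blocks, so Proposition \ref{prop:shift} reduces their number to at most $4^n$. The rows of squares are also identical blocks, and the terminals divide them into at most $k+1$ runs. Reduce each run in the same way.
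\end{proof}

\section{Deletion}\label{sec:deletion}

\subsection{Clique minors}

A \emph{clique model} $\cB$ in $\Gamma$ is a family of disjoint, connected, pairwise adjacent vertex sets.

\begin{theorem}\label{thm:clique}
There is a function $c(n,k)$, nondecreasing in both variables, with the following property. If $\Gamma$ has at most $k$ marks and a clique model $\cB$, then $\bD_n(\Gamma)$ is spanned by the subgraphs that meet at most $c(n,k)$ members of $\cB$.
\end{theorem}

We first prove two lemmas about linking a set to $\cB$. If $S$ is a vertex set with $|S|<|\cB|$, all members of $\cB$ that miss $S$ lie in one component of $\Gamma-S$. Let $C(S)$ be its vertex set. We say that $S$ \emph{guards} $X$ if $X\cap C(S)=\emptyset$. A guard of $S$ guards everything that $S$ guards.

Call $S$ \emph{tight} if $S=N(C(S))$. Every guard contains a tight one with the same component. Let $U(S)$ be the subpiece $\Gamma-C(S)$ with ports $S$. If $S$ is tight and guards all vertices of a subpiece $U$, then $U^\circ\subseteq U(S)^\circ$.

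Let $\rho(X)$ be the least size of a guard of $X$, truncated at $\lfloor|\cB|/2\rfloor$. This is the rank function of a matroid, the tangle matroid of \cite{RS10}. Submodularity follows from
\[
|N(C\cap C')|+|N(C\cup C')|\leq|N(C)|+|N(C')|,
\]
applied to the components of two guards. A flat $F$ whose rank is below the truncation is the complement of $C(S)$ for any minimum guard $S$ of $F$. This guard is tight and has no smaller guard. Only the vertices of $S$ can have neighbours outside $F$.

\begin{lemma}\label{lem:root}
Suppose that $|W|=k$, that $W$ has no guard of size less than $k$, and that $|\cB|\geq k^2+k$. Then there are disjoint connected sets $B_w\ni w$, for $w\in W$, each containing a member of $\cB$ and together meeting at most $k^2+k$ members.
\end{lemma}
\begin{proof}
Choose a rooted spanning tree in each member. By Menger's theorem, $W$ is linked by disjoint paths to the roots of any $k$ members. We perform $k$ rounds. In each round, consider all linkages from $W$ to the roots of $k$ members not chosen before. Take one with the fewest edges outside the trees, and choose its $k$ members. This linkage meets no member that is still unchosen. Otherwise we could divert the path passing closest to that member's root along the tree, and save an edge.

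Let $\Gamma_0$ be obtained by deleting all unchosen members. Take chosen members $B_1,\dots,B_k$, unchosen members $B_1',\dots,B_k'$, and vertices $u_i\in B_i$ adjacent to $B_i'$. A set of fewer than $k$ vertices misses all members of some round, one path of that round, and some $B_i$. So it does not separate $W$ from $\{u_1,\dots,u_k\}$ in $\Gamma_0$. Link these two sets in $\Gamma_0$ by Menger's theorem, and add $B_i'$ to the path ending at $u_i$.
\end{proof}

\begin{lemma}\label{lem:robust}
Fix $k$ and a nondecreasing function $c$, and suppose that $|\cB|$ is sufficiently large. Then every set $X$ of at most $k$ vertices has a tight guard $S$, which in turn has a tight guard $S'$, such that:
\begin{enumerate}
\item $|S|$ and $|S'|$ are bounded in terms of $k$ and $c$, and $S'$ has no smaller guard;
\item for every subset $Y$ of $W=S'\setminus S$ with $|Y|\leq c(|S|)$, there are $|S|$ disjoint paths from $S$ to $W\setminus Y$ in $U(S')-Y$.
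\end{enumerate}
\end{lemma}
\begin{proof}
Put $k_0=k$, $k_{i+1}=k_i+c(k_i)$ and $\tau=2k_{k+1}+1$. Call a vertex $v$ \emph{heavy} if $\rho(N(v))\geq\tau$, and \emph{light} otherwise. Let $i\leq k$ be largest such that $X$ has a guard $S$ of size at most $k_i$ with at most $k-i$ light vertices. Take $S$ tight. For each heavy $s\in S$ choose an independent set $X_s\subseteq N(s)$ of size $\tau$.

Let $F_0$ be the flat spanned by $S$ and the sets $X_s$. Let $F_{l+1}$ be the flat spanned by $F_l$ and the neighbours of its light vertices. At most $\rho(F_l)$ vertices of $F_l$ have neighbours outside it, so $\rho(F_{l+1})\leq(\tau+1)\rho(F_l)$. Let $S'$ be a minimum guard of $F_{\tau+1}$. Then (1) holds. Moreover, $S'$ contains no light vertex of $F_\tau$, because it is tight.

Suppose that (2) fails for $Y$. Then some set $R$ with $|R|<|S|$ separates $S$ from $W\setminus Y$ in $U(S')-Y$. Let $Q$ be the set of vertices reachable from $S\setminus R$ in $U(S')-Y-R$. The set $Q\setminus S$ misses $S'$, so all its neighbours in $\Gamma$ lie in $Q\cup R\cup Y$. It also contains no member of $\cB$. Hence $S\cup R\cup Y$ guards $Q$, and
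\[
\rho(Q\cup R\cup Y)\leq|S|+|R|+|Y|<\tau .
\]
If a heavy $s\in S$ lay in $Q$, then $X_s\subseteq Q\cup R\cup Y$, which is impossible. So $R$ contains all heavy vertices of $S$. It follows that $Q$ misses $S'$, that $N(Q)\subseteq R\cup Y$, and that every vertex of $Q$ is light.

A path of light vertices that starts in $S$ and leaves $F_{\tau-1}$ contains a vertex of $F_l\setminus F_{l-1}$ for each $1\leq l\leq\tau$. These $\tau$ vertices are independent. Therefore $Q\subseteq F_{\tau-1}$ and $N(Q)\subseteq F_\tau$. Since $Y\subseteq S'$, all vertices of $Y\cap N(Q)$ are heavy.

Now $R\cup(Y\cap N(Q))$ guards $S$, and hence $X$. It has size at most $k_{i+1}$ and has fewer light vertices than $S$. This contradicts the choice of $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clique}]
We use induction on $n$, starting with $c(0,k)=0$. It suffices to find $c'$ with the following property: if $|\cB|\geq c'$ and $\xi$ is an edge or an isolated vertex, then $\bD_n(\Gamma)$ is spanned by $\Gamma\setminus\xi$ and by subgraphs meeting at most $c'$ members.

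Indeed, if $|\cB|>c'$ we can then remove one member $B$ and its incident edges, one cell at a time, using the model $\cB\setminus\{B\}$. The subgraphs produced on the way meet at most $c'+1$ members of $\cB$. Repeating this in $\Gamma-B$ proves the theorem.

To find $c'$ we apply Lemma \ref{lem:clear}. Below, ``bounded'' means bounded in terms of $n$ and $k$. Let $U_0$ be the closure of $\xi$, with interior $\xi$. Suppose that $U_{j-1}$ has been defined and that its vertices have a guard of bounded size. Apply Lemma \ref{lem:robust} to the union of this guard with the marks $M$, using the function $c(n-j,-)$. Put
\[
U_j'=U(S),\qquad U_j=U(S'),\qquad M_j=M\cup S .
\]

Consider the graph $(\Gamma\setminus U_j^\circ)-S$, with the clique model formed by the members of $\cB$ inside $C(S')$. In it, $W=S'\setminus S$ has no smaller guard, since adding $S\cap S'$ to one would give a smaller guard of $S'$ in $\Gamma$. Lemma \ref{lem:root} gives sets $B_w$. Together with the members inside $C(S')$ that they miss, they form a clique model $\cB'$ in $\Gamma\setminus U_j^\circ$. This model contains all but boundedly many members of $\cB$.

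All marks in $\Gamma\setminus U_j^\circ$ belong to $S$. By induction, $\bD_{n-j}(\Gamma\setminus U_j^\circ)$ is spanned by subgraphs $H$ that meet at most $c(n-j,|S|)$ members of $\cB'$. Given $H$, let $Y$ be the set of those $w$ for which $B_w$ meets $H$. Take the paths of Lemma \ref{lem:robust}(2), whose inner vertices we may assume lie in $U_j^\circ$. Extend each path by the set $B_w$ at its end, and add $g$ further members of $\cB\cap\cB'$ that miss $H$.

With connecting edges, these sets form a piece $G$ with ports $S$. It meets $U_j'$ and $H$ only in $S$, and it has as a minor the complete graph on $S$ and $g$ other vertices. By Corollary \ref{cor:drawing}, a bounded value of $g$ ensures that $U_j'\preceq G$. Put $K=U_j'\cup G$. Lemma \ref{lem:mirror} gives a section of $\bD_j(K)\to\bB_j(U_j')$, and $K\cup H$ meets boundedly many members of $\cB$. So Lemma \ref{lem:clear} applies.
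\end{proof}

\begin{corollary}\label{cor:sink}
Let $U$ be a piece with at most $k$ marks, let $j\leq n$, and put $c=c(n,k)$. Let $X_0,\dots,X_c$ be disjoint connected vertex sets, each containing a port. Then $\bB_j(U)$ is spanned by the cubes $\bB_j(U-X_i)$.
\end{corollary}
\begin{proof}
Form $\Gamma$ from the double $U\cup_Z\bar U$ by adding an edge between every two ports. The sets $X_i$ form a clique model, so $\bD_j(\Gamma)$ is spanned by the subgraphs $\Gamma-X_i$. The collapse $\bD_j(\Gamma)\to\bB_j(U)$ has a section by Lemma \ref{lem:mirror}, and it sends $\bD_j(\Gamma-X_i)$ into $\bB_j(U-X_i)$.
\end{proof}

\subsection{Flat walls}

The next lemma says that, stably, a non-planar spot lets two paths cross.

\begin{lemma}\label{lem:cross}
Let $G$ be a simple $3$-connected non-planar graph with distinct ports $s_1,t_1,s_2,t_2$. Then $G$ dominates the piece consisting of the two edges $s_1t_1$ and $s_2t_2$.
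\end{lemma}
\begin{proof}
The diagram of this piece has at most four generators: the unit, the two edges and their product. Send each edge to a path in $G$ with the same ends that avoids the other two ports. If $n\geq2$, the boundary of the product cell becomes a loop $\gamma$ in the connected space $D_2(G)$. The stable map extends over this cell if $\gamma$ vanishes in $\pi_1(\Sigma^\infty D_2(G))=H_1(Conf_2(G))$.

Ko and Park \cite[\S3]{KP} prove that, for such $G$, this group is free abelian of rank $2b_1(G)$. It surjects onto $H_1(G\times G)$, because every circuit misses some point of $G$. So this surjection is an isomorphism. Finally, $\gamma$ bounds the product of the two paths in $G\times G$.
\end{proof}

A \emph{torso} of a graph $\Delta$ is a simple graph $G$ on a subset of its vertices such that each component of $\Delta-V(G)$ has at most two neighbours. Two vertices are adjacent in $G$ when they are adjacent in $\Delta$ or are the neighbours of such a component.

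Given a model of a $3$-connected graph in $\Delta$, there is a $3$-connected torso on which the branch sets still form a model. To construct it, repeat the following while some set of at most two vertices separates: discard a component other than the one containing the branch sets that miss the separator, and join its neighbours. Each component of $\Delta-V(G)$ meets at most two branch sets, since any branch set that meets it contains one of its neighbours. We apply this to grids, which become $3$-connected when each corner is merged with a neighbour.

A model $(B_p)$ of a square grid is \emph{flat} if, for each position $p$ off the border, all neighbours of $B_p$ lie in the eight surrounding branch sets. For a set $Q$ of positions, $G[Q]$ denotes the subgraph induced on their branch sets.

\begin{lemma}\label{lem:flat}
For every $t$ there is an $\alpha$ such that the following holds for all $r$. Every graph $U$ with no $K_t$ minor and sufficiently large treewidth has a set $A$ of at most $\alpha$ vertices such that some $3$-connected torso of $U-A$ contains a flat $r\times r$ grid model.
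\end{lemma}
\begin{proof}
We use the grid theorem \cite{RS5} and the flat wall theorem (\cite[(9.8)]{RS13}, \cite{KTW}). They give a set $A$ with $|A|\leq12288\,t^{24}$, a wall as large as we wish, and an induced subgraph $\Delta$ of $U-A$ containing the wall, with two properties. Only vertices on the outer cycle of the wall have neighbours in $U-A$ outside $\Delta$. And $\Delta$ has no two disjoint paths joining the two pairs of opposite corners.

We may assume that $\Delta$ is connected. Partition its vertices into the branch sets of a grid model, with the outer cycle in the border sets and the corners in the corner sets. Suppose that an edge with one end off the border jumps over a row or a column. Then one pair of opposite corners can be joined along that row or column, and the other pair disjointly through the edge. This is impossible, so the model is flat.

Pass to a $3$-connected torso of $U-A$ and drop the outer few rows and columns. A new edge $uv$ comes from a path that meets no branch sets other than those of $u$ and $v$. So the model remains flat.
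\end{proof}

Put $t=c(n,0)+1$. By Theorem \ref{thm:clique}, no atomic graph has a $K_t$ minor. Let $\alpha$ be given by Lemma \ref{lem:flat}.

\begin{theorem}\label{thm:flat}
For every $q$ there is a $w$ with the following property. Suppose that a piece $U$ with at most $\alpha+2$ ports occurs, and that all its proper subpieces with at most $\alpha+2$ ports have size at most $q$. Then $U$ has treewidth at most $w$.
\end{theorem}
\begin{proof}
Let $(U,Z)$ be a subpiece of the atomic graph $\Gamma$, and suppose that its treewidth is very large. Take $A$, a torso $G$ and a flat grid from Lemma \ref{lem:flat}. Put $c=c(n,\alpha)$.

Each vertex and each edge of $G$ determines a bead in $U$. The bead of a vertex $v$ consists of $v$, $A$, the edges from $v$ to $A$, and the components of $U-A-V(G)$ whose only neighbour in $G$ is $v$. The bead of an edge $uv$ consists of $u$, $v$, $A$, the edges of $U$ from $u$ to $v$, and the components whose neighbours in $G$ are $u$ and $v$. Components are taken with all their incident edges.

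Each bead is connected once $A$ is deleted. A bead that misses $Z\setminus A$ is a proper subpiece of $U$, so it has size at most $q$. Such beads therefore have boundedly many isomorphism types fixing $A$. Write $\widehat Q$ for the union of the beads of $G[Q]$.

\smallskip\noindent\emph{Step 1: a homogeneous zone.}
Consider the following properties of a square $Q$ of positions: $G[Q]$ is non-planar; some bead of $G[Q]$ meets $Z\setminus A$; some bead of $G[Q]$ has a given one of the above types. Each property passes to larger squares.

Fix a large $L$, depending only on $n$ and $q$, and divide a square off the border into $L\times L$ equal \emph{tiles}. If some tile lacks a property of the square, pass to that tile and repeat. This happens boundedly often. So if the grid is large enough we reach a square, the \emph{zone}, all of whose tiles have the same properties as the zone itself.

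As $L^2>|Z|$, no bead of the zone meets $Z\setminus A$. Let $\Theta$ be the set of types of its beads. Call a $\Theta$-drawing \emph{allowed} if it is planar or if the zone is non-planar.

\smallskip\noindent\emph{Step 2: large rectangles dominate allowed drawings.}
We claim that there is an $\ell$, depending only on $n$ and $q$, with the following property. Let $T$ be a rectangle in the zone whose sides are at least $\ell$ tiles long. Choose at most $c$ terminals of $G[T]$, in distinct branch sets and in order along its top side. Then $\widehat T$ dominates every allowed drawing with these terminals.

Let $\tau$ be a tile well inside $T$, and let $\tau^+$ be obtained from it by adding a margin of ten positions. The \emph{exits} of $\tau^+$ are the four vertices at which grid edges leave the middles of its sides. Take a $3$-connected torso $G^*$ of $G[\tau^+]$ for its grid model. As $G$ is $3$-connected, each discarded component has a neighbour outside $G[\tau^+]$. By flatness it meets a border position of $\tau^+$, and so it lies within distance three of that position. Hence $G[\tau]\subseteq G^*$. Contracting each discarded component into a neighbour exhibits $G^*$ as a minor of $G[\tau^+]$ in which the four exits remain distinct.

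By Menger's theorem in $G^*$, the ends of any bead of $G[\tau]$ can be joined to exits by disjoint paths in $G[\tau^+]$. Thus $\widehat{\tau^+}$ can serve as any bead in $\Theta$. If the zone is non-planar then so is $G^*$, and by Lemma \ref{lem:cross} the piece $\widehat{\tau^+}$ can also serve as a crossing between opposite exits.

By Corollary \ref{cor:drawing}, it is enough to dominate finitely many allowed drawings. Draw the underlying graph of one of them in the rectangle in general position, without crossings if it is planar. For large $\ell$ we can place its beads and crossings at widely separated squares $\tau^+$ and trace the rest along the grid. The free space around each square lets us reach its exits in the required cyclic order. Since domination is preserved by gluing, this proves the claim.

\smallskip\noindent\emph{Step 3: closing up in an annulus.}
For a square $Q$ in the interior of the zone, let $P(Q)$ be the union of $\widehat Q$ and the beads of the edges of $G$ that leave $G[Q]$. Its ports are $A$ and the outer ends of these edges. It is a subpiece of $\Gamma$. Mark the vertices of $A$.

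Let $Q'\subset Q$ be concentric, with $Q'$ at least $(c+1)\ell$ tiles wide and with a margin of $\ell+c+3$ tiles between them. We claim that
\begin{equation}\label{eq:annulus}
\bB_j(P(Q))\to\bB_j(P(Q'))\quad\text{factors through}\quad\bD_j(\widehat Q)\qquad(1\leq j\leq n).
\end{equation}

Choose $c+1$ disjoint horizontal rectangles, the \emph{corridors}, each $\ell$ tiles high. They start two positions to the right of $Q'$ and end at the right side of $Q$. For a corridor $T$, the vertices of $\widehat T-A$ form a connected set, which we extend to a port through the bead of one outgoing grid edge. By Corollary \ref{cor:sink}, $\bB_j(P(Q))$ is spanned by the subgraphs $P(Q)-V(\widehat T-A)$. It suffices to treat one of them.

For $0\leq l\leq c$, let $R_l$ be the ring of positions at sup-distance $l+2$ from $Q'$. Let $r_lt_l$ be the grid edge by which $R_l$ enters $T$ from above, with $t_l$ in $G[T]$. Restore each vertex $t_l$ as a new port, together with its edges in the bead of $r_lt_l$ only. Call the resulting piece $P_T$. The collapse from our subgraph to $P(Q')$ factors through $\bB_j(P_T)$.

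Let $X_l$ consist of the vertices outside $A$ of $\widehat{R_l\setminus T}$ and of the bead of $r_lt_l$. These sets are disjoint and connected, and each contains a port. By Corollary \ref{cor:sink} again, it suffices to treat one subgraph $P_T-X_i$.

Let $V$ consist of $A$ and the component of $P_T-X_i-A$ that contains $G[Q']$, together with its edges to $A$. By flatness this component stays inside the ring $R_i$. So $V$ is a subpiece of $P_T-X_i$ whose ports are just $A$ and $t_0,\dots,t_{i-1}$. It has $P(Q')$ as a subpiece, so our collapse factors through $\bB_j(V)$.

Let $Q''$ be the set of positions inside $R_i$ and outside $T$. The piece $V$ is a subgraph of a $\Theta$-drawing. Its underlying graph consists of $G[Q'']$, the edges $r_lt_l$ for $l<i$, and pendant edges carrying the beads that have lost an end. This drawing is planar if the zone is. Indeed, contracting the branch sets of $T$ gives a cycle through $t_0,\dots,t_{i-1}$ in order, and the connected graph $G[Q'']$ lies on one side of it.

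Step 2 now gives $V\preceq\widehat T$. These two pieces meet exactly in their ports, so Lemma \ref{lem:mirror} gives a section of $\bD_j(V\cup\widehat T)\to\bB_j(V)$. Since $V\cup\widehat T\subseteq\widehat Q$, this proves \eqref{eq:annulus}.

\smallskip\noindent\emph{Step 4: conclusion.}
Take $L$ large enough that the zone contains concentric squares $Q_0\subset\dots\subset Q_n$, with each consecutive pair as in Step 3. Apply Lemma \ref{lem:clear} with $M=\emptyset$, $M_j=A$ and
\[
U_j=P(Q_j),\qquad U_j'=U_{j-1},\qquad H=\Gamma\setminus U_j^\circ,\qquad K=\widehat{Q_j}.
\]
The subgraph $K\cup H$ is proper, since it misses the interiors of the beads of the edges leaving $G[Q_j]$. So $\Sus D_n(\Gamma)$ is spanned by proper subgraphs, and $\Gamma$ is not atomic. This is a contradiction.
\end{proof}

\section{Applications: Generalized homology theories}\label{sec:applications}

\subsection{A fixed number of points}

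\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that there are infinitely many atomic graphs. Apply Corollary \ref{cor:konig} to the set of all pieces with at most $\alpha+2$ ports that occur. By Theorem \ref{thm:flat}, infinitely many of these pieces have treewidth at most some $w$.

Call a piece \emph{$k$-decomposable} if it has at most $k$ ports and either has size at most $3$ or is the union of two proper $k$-decomposable subpieces. A graph of treewidth at most $w$ has branchwidth at most $w+1$ \cite{RS10}. So the pieces just found are $k$-decomposable for $k=w+\alpha+4$.

Apply Corollary \ref{cor:konig} again, now to the set of all $k$-decomposable pieces that occur. It gives a $q$ and infinitely many pieces of size at most $\max(3,2q)$, which is absurd. Hence there are finitely many atomic graphs.

Now let $\Gamma$ be any graph, subdivided so that it has no loops and Abrams' theorem applies. By induction on size, $\Sus D_n(\Gamma)$ is spanned by minor maps from atomic graphs $\Gamma'$. Up to homotopy, such a map sends vertices to vertices and edges to embedded paths. Its image $H$ then meets each tree $T_v$ in a subtree with at most $\deg(v)+1$ leaves. So $H$ is $N$-small for an $N$ depending only on $n$. The map $D_n(\Gamma')\to Conf_n(\Gamma)$ factors through $Conf_n(H)$, which proves the ordered statement. Taking homotopy orbits of the free $S_n$-actions gives the unordered one.
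\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology} and Corollary \ref{cor:cohomology}]
Part (1) of each statement follows by applying $E_i$ or $E^i$ to the splitting.

The objects of the graph minor category are connected graphs. In a connected graph, an $N$-small subspace lies in a connected subcomplex $H^+$ of bounded homeomorphism type: complete its partial edges and add paths joining its components. Contracting edges at bivalent vertices turns $H^+$ into a minor of bounded size. The contraction maps of \cite[\S3]{ABGM} for such edges are equivalences.

So any additive functor applied to $\Sus Conf_n$ or $\Sus UConf_n$ gives a representation generated by its values on finitely many graphs, chosen independently of the functor. The representation is finitely generated if these values are. The configuration spaces have the homotopy type of finite complexes, so this proves part (2) of each statement.

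Finally, $p$-completions of finite spectra have the Krull--Schmidt property, since their endomorphism rings are finitely generated $\Z_p$-modules. An indecomposable summand for $\Gamma$ is therefore a summand for one of the finitely many graphs of size at most $N$.
\end{proof}

\subsection{All numbers of points}

Let $\Gamma$ have no isolated vertices. We model $\coprod_n UConf_n(\Gamma)$ by the cube complex $K(\Gamma)=\coprod_nK_n$ of \'{S}wi\k{a}tkowski \cite{Sw}; see \cite{CL} and \cite[\S7]{KR} for its ordered version. A cell records the number of points on each edge and a state at each vertex. A vertex is empty, is occupied, or has a point moving along one of its half-edges. Edge stabilization $x_e$ adds a point to the edge $e$. Thus
\[
\cE_i(\Gamma)=\bigoplus_nE_i(UConf_n(\Gamma))
\]
is a module over the polynomial ring $P=\Z[x_e]$, graded by the \emph{weight} $n$. Theorem \ref{thm:all-n} follows from Theorem \ref{thm:homology} and Proposition \ref{prop:weight} below. We begin with a transfer argument that goes back to Dold \cite{Do}.

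\begin{lemma}\label{lem:dold}
Each $x_e$ is split injective on $\Sus K(\Gamma)$. Variables from distinct components of $\Gamma$ form a regular sequence on $\cE_i(\Gamma)$.
\end{lemma}
\begin{proof}
Let $\tau_{n,k}\colon\Sus K_n\to\Sus K_k$ be the transfer for the covering that selects $k$ of the points, followed by forgetting the others. On cellular chains it sums over the ways of forgetting $n-k$ stationary points. Hence, on chains,
\[
\tau_{n,k}x_e=\tau_{n-1,k}+x_e\tau_{n-1,k-1}.
\]
The maps $\tau_{n,k}$ assemble to $\Psi_n\colon\Sus K_n\to\bigvee_{k\leq n}\Sigma^\infty (K_k/x_eK_{k-1})$. On chains we have $\Psi_nx_e=(\Psi_{n-1},0)$, and the last component of $\Psi_n$ is the quotient map. By induction $\Psi_n$ is a homology isomorphism. So $x_e$ followed by the first $n$ components of $\Psi_n$ is a homology isomorphism of finite spectra, and thus an equivalence.

The second claim follows because $K(\Gamma)$ is the product of the complexes of the components.
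\end{proof}

Let $\fm=(x_e)\subset P$. A graded module $M$ is \emph{$r$-regular} if each local cohomology module $H^p_\fm(M)$ vanishes in weights above $r-p$. Equivalently, each $\operatorname{Tor}^P_p(M,\Z)$ vanishes in weights above $r+p$. This equivalence needs no finiteness hypothesis \cite[Proposition 2.4]{CJR}. The second description shows that regularity is unchanged on dividing by a regular sequence of variables. It also shows that a nonnegatively graded $r$-regular module is generated in weights at most $r$. We bound regularity using complexes that are exact away from $\fm$, in the manner of \cite{GLP}.

\begin{proposition}\label{prop:weight}
If $E$ is connective, then $\cE_i(\Gamma)$ is generated in weights at most $2i$.
\end{proposition}
\begin{proof}
We prove that $\cE_i(\Gamma)$ is $2i$-regular, by induction on $i$ and for all graphs at once. The module vanishes for $i<0$.

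Let $R$ be the suspension spectrum of the free commutative monoid on the edges, a weight-graded commutative ring spectrum. The cell structure gives $\Sus K(\Gamma)\simeq\bigotimes_vL_v$, with the tensor product taken over $R$. Here we cancel the occupied state at $v$ against one half-edge, so that $L_v$ is the cofiber of a map $R(-1)^{\deg v-1}\to R$. The entries $\lambda_{v,a}$ of this map are the differences between the variable of that half-edge and those of the others. Omitting the factor $L_v$ gives the complex of the graph in which $v$ is replaced by $\deg v$ leaves.

The module $L_v$ is the $1$-skeleton of the Koszul object $J_v=\bigotimes_aR/\lambda_{v,a}$. Filter $J_v$ by putting its $(s+1)$-skeleton in filtration $s\geq0$. Choose one variable $y_b$ in each component of $\Gamma$, and give
\[
X=\bigotimes_vJ_v\otimes\bigotimes_bR/y_b
\]
the product filtration. The forms $\lambda_{v,a}$ and $y_b$ span all integral linear forms. So $H_*(X;\Z)$ is an exterior algebra on classes of degree one and weight one. Hence the weight $n$ part of $X$ is $n$-connective, and $E_i(X)$ lies in weights at most $i$.

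Consider the spectral sequence of this finite filtration in $E$-homology. Let $C_s^{(i)}=E_{i+s}(\operatorname{gr}_sX)$ be the $i$th row of its first page. By Lemma \ref{lem:dold}, $C^{(i)}_0=\cE_i(\Gamma)/(y)$. For $s\geq1$, the module $C_s^{(i)}$ is a sum of modules
\[
\big(\cE_{i-m}(\Gamma')/(y)\big)(-s-m),
\]
where $\Gamma'$ is obtained by replacing $m\geq1$ vertices by leaves. By induction, $C_s^{(i)}$ is $(2i+s-1)$-regular for $s\geq1$. The corresponding bound also holds in the lower rows.

The second page is $\fm$-power torsion. To see this, first note that inverting any $y_b$ kills every stage of the filtration. Next invert some $\lambda_{v,a}$. Each inclusion of consecutive skeleta of $J_v$ factors through a module having $R/\lambda_{v,a}$ as a tensor factor, so it becomes null. The sequence of skeleta then splits into sequences concentrated in single filtration degrees. Hence the transition maps of $X$ become null too, and the localized second page vanishes.

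We can therefore compute the homology of a row from the local cohomology of its terms. The module $H_s(C^{(i)})$ is filtered by subquotients of the modules $H^p_\fm(C^{(i)}_{s+p})$. For $s\geq1$ it thus lies in weights at most $2i+s-1$, and similarly in the lower rows.

Now $H_0(C^{(i)})$ is filtered by a subquotient of $E_i(X)$ and by the images of differentials from subquotients of $H_r(C^{(i-r+1)})$, for $r\geq2$. The latter lie in weights at most $2(i-r+1)+r-1<2i$. So $H_0(C^{(i)})$ lies in weights at most $2i$.

Finally, consider $H^p_\fm(C_0^{(i)})$ in the local cohomology spectral sequence of the row. It receives differentials only from the modules $H_\fm^{p+s-1}(C_s^{(i)})$ with $s\geq1$, which lie in weights at most $2i-p$. What survives is a subquotient of $H_{-p}(C^{(i)})$. This is zero for $p>0$, and lies in weights at most $2i$ for $p=0$. So $C_0^{(i)}$ is $2i$-regular, and by Lemma \ref{lem:dold} so is $\cE_i(\Gamma)$.
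\end{proof}

\end{document}
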